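\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title[The Potts model beyond planarity]{Flows, height functions and the Potts model beyond planarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In two dimensions, a ferromagnetic Potts model with $q\geq 5$ states is believed never to have a scale-invariant critical point. We prove this for every $q\geq5$ on a class of non-planar lattices that contains all slabs $\Z^2\times F$ and the square lattice with arbitrary ferromagnetic diagonal couplings.

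More precisely, we show that at the transition point the free energy of an interface forced around an annulus of fixed shape is unbounded. In particular, the box-crossing property fails.

The proof attaches to the large random-cluster components a height function with values in $\Z_2*\Z_3$, and plays reflection positivity against the non-amenability of this group.
\end{abstract}

\maketitle

\section*{Introduction}

Much of what is known about the Potts model in two dimensions comes from representations that exist only on planar graphs. On the square lattice they confirm Baxter's prediction~\cite{Bax}. For $q\leq4$ the transition point is a critical point at which crossing probabilities are non-degenerate on all scales~\cite{DCST}, and for $q>4$ the transition is of first order~\cite{Disc,RS}. The same holds on isoradial graphs~\cite{DLM}.

None of these proofs applies once two edges are allowed to cross. One nevertheless expects that for $q\geq5$ no short-range Potts ferromagnet in two dimensions has such a critical point. For non-planar lattices this is known when $q$ is large~\cite{KS,LMMRS} or when the interaction is widely spread out~\cite{BCC,GM}. Here we treat every integer $q\geq5$, with no small parameter, on a class of lattices that includes
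\begin{itemize}
\item the slabs $\Z^2\times\{1,\dots,k\}^{d-2}$ of any thickness, and more generally $\Z^2\times F$ for any finite connected graph $F$,
\item the square lattice with nearest-neighbour and diagonal couplings in any ratio.
\end{itemize}
Let $\mathcal I_n$ be the free energy cost of imposing two different spins, rather than the same spin, on the two boundaries of a square annulus with radii $n$ and $2n$. Boundedness of $\mathcal I_n$ is the finite-size form of scale invariance, and it holds at the critical point of $\Z^2$ for $q\leq4$~\cite{DCST}. Our main result, Theorem~\ref{thm:main}, is that for $q\geq5$ the sequence $\mathcal I_n$ is \emph{unbounded} at the transition point.

This falls short of the full conjecture in one respect. On $\Z^2$, unboundedness of $\mathcal I_n$ is equivalent to a jump of the magnetization~\cite{DCST,DCT}. That equivalence is not known for non-planar lattices, and we do not prove it.

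Our starting point is the coupling of spins, percolation and height functions of Lis~\cite{Lis}. There the height is a sum of contributions of nested clusters, and its localization is deduced from the known order of the transition. We argue in the opposite direction, and change the construction in two ways:
\begin{itemize}
\item dual spins, which require planarity, are replaced by flows on the clusters, with values in $\Z_2$ or $\Z_3$. This needs $q\geq 2+3$;
\item the contributions of nested clusters are multiplied in the free product $\Z_2*\Z_3$ instead of being added.
\end{itemize}
The resulting height function is not defined on the lattice itself. It appears at large scales if $\mathcal I_n$ is bounded, because distinct large clusters then do not cross. It lives on a transient tree, and we show that this is incompatible with reflection positivity. For $q=4$ one can only form $\Z_2*\Z_2$, whose tree is a line, and no contradiction arises.

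We note that emergent planarity was discovered for finite-range Ising models in~\cite{ADTW}. Our local modifications follow the gluing lemmas for slabs~\cite{DST,NTW,MR}, and are combined with a counting argument in the style of~\cite{BK}. Flows on random-cluster configurations appear in~\cite{GJ}, and heights with values in a free product appear in the theory of tilings~\cite{KK}. Transferring harmonicity by the Cauchy--Schwarz inequality of reflection positivity is an idea of~\cite{ADHLM}. Spectral arguments related to those of Sect.~\ref{sec:harm} are used for real-valued heights in~\cite{DKLM,OAI}, and with axis and diagonal mirrors for spin models in~\cite{Rot}.

The plan of the paper is the following.
\begin{itemize}
\item Sect.~\ref{sec:model} contains the definitions and the main theorem.
\item In Sect.~\ref{sec:planar} we show that bounded interfacial free energy makes the percolation model planar at large scales.
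\item In Sect.~\ref{sec:height} we construct the height function.
\item In Sect.~\ref{sec:prop} we prove that it is reflection positive, has logarithmic fluctuations and is transient.
\item In Sect.~\ref{sec:harm} we prove that its correlations are asymptotically harmonic, and reach a contradiction.
\end{itemize}

\section{The model}\label{sec:model}

\subsection{Lattices}
We call the lines $\{x_1=k\}$, $\{x_2=k\}$ and $\{x_1\pm x_2=k\}$, $k\in\Z$, \emph{mirrors}. Let $\mathsf G=(\mathsf V,\mathsf E)$ be a connected simple graph with couplings $J_e\in(0,\infty)$. Each vertex has a position in $\R^2$. Several vertices may share a position, but a bounded set contains only finitely many vertices. We assume that
\begin{enumerate}
\item[(i)] the isometry group of $\Z^2$ acts on $\mathsf G$ by automorphisms that preserve the couplings and move the positions accordingly,
\item[(ii)] no edge has endpoints strictly on opposite sides of a mirror, and the reflection in a mirror fixes every vertex lying on it.
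\end{enumerate}
Edges are drawn as straight segments, which may cross or overlap. Distances and diameters refer to positions and to the supremum norm. By (ii), edges have length at most one.

\begin{remark}
Slabs satisfy (i) and (ii). To include diagonal couplings, subdivide each diagonal by its own midpoint vertex. Two edges in series, each with $e^{J}-1=v$, act as a single edge with $e^J-1=v^2/(q+2v)$, and this takes all positive values.
\end{remark}

Let $\Lambda_r(x)=x+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$, and let $A(r,R)$ be the closure of $\Lambda_R\setminus\Lambda_r$. We identify a region with the subgraph it contains. Centres and radii of boxes in $\mathsf G$ are rounded to integers, so no edge crosses the boundary of a box.

\subsection{Spin model}
The Potts model gives to $\mathrm s\in\{1,\dots,q\}^{\mathsf V}$ the weight
\[
\exp\Big(\sum_{e=\{x,y\}}J_e\mathbf 1\{\mathrm s(x)=\mathrm s(y)\}\Big).
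\]
Let $Z_n^{ij}$ be its partition function on $A(n,2n)$ with spin $i$ on the outer boundary and spin $j$ on the inner boundary. The \emph{interfacial free energy} is
\[
\mathcal I_n=\log\big(Z_n^{11}/Z_n^{12}\big).
\]

\begin{theorem}\label{thm:main}
Let $q\geq5$ be an integer, and let $(\mathsf G,J)$ satisfy \textnormal{(i)} and \textnormal{(ii)}.
\begin{enumerate}
\item The sequence $\mathcal I_n$ is not bounded away from both $0$ and $\infty$.
\item If $J$ is a limit of couplings with positive spontaneous magnetization, in particular if $J$ is the transition point, then
\[
\limsup_{n\to\infty}\mathcal I_n=\infty .
\]
\end{enumerate}
\end{theorem}

\subsection{Bond percolation}
The random-cluster measure on a finite subgraph with boundary condition $\xi$ gives to a set $\omega$ of open edges the weight $q^{k(\omega^\xi)}\prod_{e\in\omega}(e^{J_e}-1)$, where $k(\omega^\xi)$ counts the connected components after wiring according to $\xi$. We freely use the FKG inequality, finite energy, the domain Markov property and comparison of boundary conditions, see~\cite{Gri}. A \emph{cluster of a region} is a connected component of the restriction of $\omega$ to that region.

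Let $u(r,R)$ be the probability that an open path crosses $A(r,R)$ from one boundary to the other, when all boundary vertices are wired together. The Edwards--Sokal coupling gives
\[
e^{-\mathcal I_n}=1-u(n,2n).
\]
The Markov property and comparison of boundary conditions give the following bound, which we use repeatedly.
\begin{enumerate}
\item[(D)] Let $A$ be a translate of $A(r,R)$ and let $W$ be a possibly empty set of vertices. Condition on all edges outside $A$ and all edges touching $W$, and suppose that no open edge of $A$ joins $W$ to its complement. Then the probability of a crossing of $A$ avoiding $W$ is at most $u(r,R)$.
\end{enumerate}

Part (2) of the theorem follows from part (1). Indeed, call $x\in m\Z^2$ bad if $x+A(m,2m)$ is crossed. An infinite cluster produces an infinite path of bad sites, and a fixed proportion of the sites of any such path have disjoint annuli. By (D) and the Peierls argument, there is an absolute constant $\eps_0>0$ such that the magnetization vanishes whenever $u(m,2m)<\eps_0$ for some $m$. This condition is open in $J$. In the setting of (2) we therefore have $u(m,2m)\geq\eps_0$ for all $m$, and (1) applies.

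We prove (1) by contradiction. \emph{From now on we assume that for some $c_0>0$,}
\begin{equation}\label{eq:B}
c_0\leq u(n,2n)\leq1-c_0\qquad\text{for all }n\geq1.
\end{equation}
The constants $c,C,\alpha>0$ depend only on $\mathsf G,J,q,c_0$ unless indicated otherwise.

\section{Planarity at large scales}\label{sec:planar}

\subsection{Crossing estimates}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item We have $u(r,R)\leq C(r/R)^\alpha$. There is a unique infinite-volume measure $\phi$, and its clusters are finite. Conditioning on the edges outside $\Lambda_R$ changes the probability of an event in $\Lambda_r$ by at most $C(r/R)^\alpha$.
\item The number of clusters of $A(n,2n)$ that cross it has an exponential tail, uniformly in $n$. In particular, the expected number of clusters of diameter at least $r$ meeting $\Lambda_r$ is at most $C$.
\item We have $\phi(\Lambda_n\leftrightarrow\partial\Lambda_{2n})\geq c$ for all $n$.
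\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply (D) to the disjoint annuli $A(4^kr,2\cdot4^kr)$. For the remaining claims, couple any boundary condition on $\Lambda_R$ monotonically with the free one by exploring the vertices joined to $\partial\Lambda_R$. The two configurations agree in $\Lambda_r$ unless the exploration reaches it.

(2) Reveal the clusters of the annulus one at a time, starting from the inner boundary. By (D), after each crossing cluster another one is found with probability at most $1-c_0$. A cluster of diameter at least $r$ meeting $\Lambda_r$ crosses one of boundedly many annuli of size comparable to $r$.

(3) Work under the wired measure on $A(20n,40n)$. A crossing of this annulus crosses $x+A(n,2n)$ for one of boundedly many points $x\in n\Z^2\cap\partial\Lambda_{30n}$. Call this event $\mathcal A$, and let $\mathcal B$ be the event that $x+A(4n,8n)$ is not crossed. By (D), $\mathcal B$ has probability at least $c_0$ given $\mathcal A$. On $\mathcal B$, exploring the vertices joined to $\partial\Lambda_{8n}(x)$ leaves a free measure on a graph containing $\Lambda_{4n}(x)$. Hence $\mathcal A$ has probability at most $\phi(\mathcal A)$ given $\mathcal B$. It follows that $c_0\leq u(20n,40n)\leq C\phi(\Lambda_n\leftrightarrow\partial\Lambda_{2n})$.
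\end{proof}

\subsection{Contacts between clusters}
Fix $R\geq3$, and let $D=\Lambda_{Rn}$ and $D'=\Lambda_{(R-1)n}$. In this subsection and the next, clusters are clusters of $D$.

A vertex is \emph{$r$-central} if it lies on a simple open path in $D$ whose endpoints are both at distance at least $r$ from it. A vertex of $D'$ is an \emph{$r$-contact} if its cluster has diameter at least $r$, and it is within distance $3$ of an $r$-central vertex of a different cluster.

\begin{lemma}\label{lem:contact}
For $C\leq r\leq n/10$, the expected number of $r$-contacts is at most $C(Rn/r)^2$.
\end{lemma}

\begin{proof}
Consider an open edge $\{v,v'\}$ within distance $r/10$ of $D'$. Call it a \emph{fork with base $v$} if, after its removal, $v$ and $v'$ lie in different clusters, $v$ is joined to distance $r/4$ by two edge-disjoint open paths, and $v'$ is joined to distance $r/4$ by one.

Let $y$ be a contact, let $x$ be a central vertex as in the definition, and let $\gamma$ be the path through $x$. Let $\gamma'$ be an open path from $y$ to distance $r/2$. A shortest path in $\mathsf G$ from $x$ to $y$ has bounded length. Take its part between the last vertex on $\gamma$ and the next vertex on $\gamma'$. Open the edges of this part, and close all other edges at its interior vertices. The paths $\gamma$ and $\gamma'$ remain open, and the new path is the only connection between them. Its first edge is therefore a fork. By finite energy, it is enough to bound the expected number of forks.

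Remove all forks, and call the resulting components of $\omega$ in $D$ \emph{nodes}. The nodes and the forks form a forest. Call a node \emph{big} if it contains a path from an endpoint of a fork to distance $r/4$, and let $M$ be the number of big nodes. Every leaf is big. If the base of a fork lies in a node of degree at most two, then one of the two paths from the base stays in that node, which is thus big. In a forest, the degrees that are at least three sum to at most three times the number of leaves. Hence there are at most $3M+2M$ forks.

Let $s=\lfloor r/40\rfloor$. Every big node contains a path crossing both $z+A(s,2s)$ and $z+A(4s,8s)$, for one of $C(Rn/r)^2$ points $z\in s\Z^2$. These annuli lie in $D$. All open paths in $D$ between two given nodes pass through a common fork, and this fork cannot lie in both annuli. So different nodes determine different pairs consisting of a crossing cluster of the first annulus and a crossing cluster of the second. Lemma~\ref{lem:basic}(2) now bounds the expectation of $M$.
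\end{proof}

\subsection{Large clusters do not cross}
For a planar path $\gamma$ from $\gamma_-$ to $\gamma_+$ and a point $x\notin\gamma$, let $\vartheta_\gamma(x)$ be the total increment of the argument of $\gamma-x$. If each of $\gamma,\gamma'$ avoids the endpoints of the other, their algebraic intersection number $I(\gamma,\gamma')\in\Z$ is given by
\begin{equation}\label{eq:I}
2\pi I(\gamma,\gamma')=\vartheta_\gamma(\gamma'_-)-\vartheta_\gamma(\gamma'_+)+\vartheta_{\gamma'}(\gamma_+)-\vartheta_{\gamma'}(\gamma_-).
\end{equation}
It vanishes for disjoint paths. It is invariant under deformations during which neither path meets an endpoint of the other.

\begin{proposition}\label{prop:nocross}
Fix $R\geq3$ and $\eps\in(0,1/10)$. With probability tending to one as $n\to\infty$, the following holds. If $\gamma,\gamma'$ are simple open paths in $\Lambda_{(R-2)n}$ that lie in different clusters of $D$, and each stays at distance at least $\eps n$ from the endpoints of the other, then $I(\gamma,\gamma')=0$.
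\end{proposition}

\begin{proof}
For a cluster $\cC$, let $\mathsf N(\cC)$ be the set of vertices outside $\cC$ within distance $2$ of an $(\eps n/2)$-central vertex of $\cC$. Let $\cC$ be the cluster of $\gamma$ and write $\mathsf N=\mathsf N(\cC)$. A path that stays within distance $\eps n/4$ of $\gamma'$ and avoids $\cC\cup\mathsf N$ does not meet $\gamma$ in the plane. It is therefore enough to turn $\gamma'$ into such a path by changes made in boxes of radius $\eps n/4$ centred on $\gamma'$. We may assume that $\gamma'$ has diameter at least $\eps n/2$, since otherwise it is disjoint from $\gamma$.

Fix an integer $t\geq1$ and numbers $\eta_1,\dots,\eta_{t+3}>0$ with $\eta_1=\eps/10$ and $\eta_{j+1}\leq\eta_j/(100t)$. Suppose that there are at most $t$ of the $(\eps n/2)$-contacts. The vertices of $\gamma'\cap\mathsf N$ are such contacts, so removing them cuts $\gamma'$ into at most $t+1$ segments. For some $j\leq t+2$, no segment has diameter in $[\eta_{j+1}n,\eta_jn)$. Call a segment \emph{long} if its diameter is at least $\eta_jn$.

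For large $n$, each part of $\gamma'$ before, between or after the long segments has diameter at most $r_j=2(t+1)\eta_{j+1}n$. Discard the initial and the final part. Let $x$ be the last vertex of a long segment and $x'$ the first vertex of the next long segment, and set $Q=\Lambda_{\eta_jn/4}(x)$. If $x$ and $x'$ are joined by an open path in $Q\setminus(\cC\cup\mathsf N)$, we use this path instead of the part of $\gamma'$ between them. If this is always possible, we are done.

Otherwise the following event $\mathcal B_j$ occurs. There are a cluster $\cC$ and a vertex $x\in\Lambda_{(R-2)n}$, outside $\cC\cup\mathsf N$ and adjacent to $\mathsf N$, such that
\begin{enumerate}
\item[(a)] the cluster $\mathcal K$ of $x$ in $Q\setminus(\cC\cup\mathsf N)$ reaches $\partial Q$,
\item[(b)] an open path avoiding $\cC\cup\mathsf N\cup\mathcal K$ joins $\Lambda_{r_j}(x)$ to $\partial Q$.
\end{enumerate}
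Let $M_j$ be the number of $(\eta_jn/5)$-contacts. Under (a), all vertices of $\mathcal K$ adjacent to $\mathsf N$, including $x$, are such contacts.

Fix $x$ and a vertex within distance $3$ of it. Reveal the cluster $\cC$ of the latter vertex, which determines $\mathsf N$, and then reveal $\mathcal K$. The only unrevealed edges of $Q$ that touch $\cC\cup\mathcal K$ join $\mathcal K$ to $\mathsf N$, and (b) does not depend on them. If $\mathcal K$ has at most $t_j$ vertices adjacent to $\mathsf N$, then conditioning these edges to be closed costs a factor at most $C^{t_j}$. After this, (D) applies with $W=\cC\cup\mathcal K$. Summing over $x$, we get for every $t_j\geq1$ that
\[
\phi(\mathcal B_j)\leq\phi(M_j>t_j)+C^{t_j}\,\phi[M_j]\,u(r_j,\eta_jn/4).
\]
By Lemma~\ref{lem:contact}, the expectation $\phi[M_j]$ is bounded in terms of $R$ and $\eta_j$. We can therefore choose $t,t_1,\eta_2,t_2,\eta_3,\dots$ in this order so that the total probability of failure is arbitrarily small for all large $n$.
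\end{proof}

\subsection{Circuits}
A \emph{circuit} is a closed open path that winds once around the origin.

\begin{proposition}\label{prop:circuit}
For all large $n$, the annulus $A(n,4n)$ contains a circuit with probability at least $c$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(3) and (1), there is $\delta\in(0,1/10)$ for which the following has probability at least $c$. There is a simple open path $\gamma$ in $\Lambda_{2n}$ from $\Lambda_n$ to $\partial\Lambda_{2n}$ whose $3\delta n$-neighbourhood has area less than $n^2/4$.

Let $\gamma'$ be the rotation of $\gamma$ by $\pi/2$. The vectors $\gamma_+-\gamma_-$ and $\gamma'_+-\gamma'_-$ generate a lattice $\mathcal L$ of covolume at least $n^2$. Call $z\in\R^2$ bad if an endpoint of one of the paths $\gamma,\gamma'+z$ is within distance $3\delta n$ of the other path. The bad set has area less than $n^2$, so it is avoided by some coset $z_0+\mathcal L$. In the torus $\R^2/\mathcal L$, the two paths project to closed curves that generate the homology. Hence
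\[
\sum_{z\in z_0+\mathcal L}I(\gamma,\gamma'+z)=\pm1 .
\]
So $I(\gamma,\gamma'+z)$ is odd for some $z$ that is not bad, and necessarily $z\in\Lambda_{4n}$.

Fix $\delta'$ much smaller than $\delta$. Round $z$ and the four endpoints to the grid of mesh $\delta'n$. Record the four angles in \eqref{eq:I}, taken around the rounded endpoints, modulo $4\pi$ and up to an error $1/10$. The number of possible records is bounded, so one of them occurs with probability at least $c'>0$, independent of $n$.

Let $\mathcal A$ be the event that $\Lambda_{7n}$ contains a simple open path whose endpoints are within $\delta'n$ of the first two recorded points, which stays at distance at least $2\delta n$ from the other two, and which has the recorded angles around them. Define $\mathcal A'$ in the same way for the second path. Both events are increasing, and by lattice invariance both have probability at least $c'$.

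Take a path realizing $\mathcal A$ and a path realizing a translate of $\mathcal A'$ by at most $\delta'n$. Each stays at distance at least $\delta n$ from the endpoints of the other. Moving a base point by $C\delta'n$ changes an angle in \eqref{eq:I} by at most $C\delta'/\delta$. So their intersection number is odd. By Proposition~\ref{prop:nocross}, outside an event of vanishing probability they are connected in $\Lambda_{10n}$.

Let $w_1,\dots,w_k$ go once around $\partial\Lambda_{20n}$ in steps of at most $\delta'n$, with $k\leq C/\delta'$. By FKG, the translates of $\mathcal A$ and $\mathcal A'$ by all the $w_i$ occur simultaneously with probability at least $(c')^{2k}$. The $i$-th path of the second kind is then connected within $\Lambda_{10n}(w_i)$ to the $i$-th and the $(i+1)$-th path of the first kind. This gives a circuit in $A(10n,30n)$, and the claim follows by changing $n$.
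\end{proof}

\begin{corollary}\label{cor:nested}
The number of clusters that lie in $A(r,tr)$ and contain a circuit tends to infinity in probability as $t\to\infty$, uniformly in $r\geq C$.
\end{corollary}

\begin{proof}
Fix a large $k$. With probability at least $c/2$, the annulus $A(s,4s)$ contains a circuit and neither $A(s/k,s)$ nor $A(4s,4ks)$ is crossed. By Lemma~\ref{lem:basic}(1), this probability is at least $c/4$ given the edges outside $\Lambda_{4k^2s}$. Apply this along a sufficiently sparse geometric sequence of scales $s$, from the outside in.
\end{proof}

\section{The height function}\label{sec:height}

\subsection{Flows}
Let $G_1=\Z_2$ and $G_2=\Z_3$, and let $G_3,\dots,G_{q-3}$ be trivial groups, so that $\sum_i|G_i|=q$. Given $\omega$, each cluster independently chooses a \emph{type} $i$ with probability $|G_i|/q$. It then chooses a uniform divergence-free $G_i$-valued flow on its open edges. We write $\mathbf P$ for the joint law and $\mathbf E$ for its expectation.

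Lattice symmetries act on these configurations. We use the convention that those reversing the orientation of the plane also change the sign of the flow. Then $\mathbf P$ is invariant, and the winding number of a flow around a point transforms as a scalar.

\begin{lemma}\label{lem:RP}
Let $\Theta$ be the action of the reflection in a mirror. If $F$ is a bounded function of the configuration strictly on one side of the mirror, then $\mathbf E[F\cdot\Theta F]\geq0$.
\end{lemma}

\begin{proof}
Since all clusters are finite, it is enough to consider the free measure on a finite symmetric subgraph. A cluster with $k$ vertices and $l$ open edges carries $|G_i|^{l-k+1}$ flows. The joint weight is therefore local:
\[
\prod_{x\in\mathsf V}|G_{i(x)}|\prod_{e\in\omega}\frac{e^{J_e}-1}{|G_{i(e)}|}.
\]
Here $i(\cdot)$ denotes the type, types agree along open edges, and the flow is divergence-free.

Fix the types of the vertices on the mirror and the states of the edges lying in it. The flows on the two sides extend to the mirror if and only if, for each component of open edges in the mirror, the outflows to the two sides sum to zero. The number of extensions is then constant. By our sign convention, the condition says that one side and the $\Theta$-image of the other side have the same outflows. Given these outflows as well, the two are independent and identically distributed.
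\end{proof}

\subsection{Increments}
Let $\Gamma=\Z_2*\Z_3$. Fix $n$ and a small $\delta$, and set $w=\lfloor\delta n\rfloor$. We call a cluster of $\mathsf G$ \emph{large} if its diameter is at least $n$. We call the points, edges and faces of $n\Z^2$ \emph{coarse}.

The \emph{corridor} of an oriented coarse edge $e$ is the $n\times2w$ rectangle with axis $e$. Consider the open edges of large clusters that lie in the corridor but not in its long sides. A connected component of these edges that touches both long sides is a \emph{strand}. The \emph{feet} of a strand are its first and last vertex on each long side. Its \emph{flux} is the total flow entering it from the left long side.

We order the strands along $e$ by their first feet on the left side, with any local rule for ties. We define $g_e\in\Gamma$ to be the product of their fluxes in this order. It depends only on the configuration within distance $2n$ of $e$.

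Given $L$ and $\eps$, let $\mathcal G$ be the event that
\begin{enumerate}
\item[(G1)] every cluster meeting $\Lambda_{Ln}$ lies in $\Lambda_{L^2n}$,
\item[(G2)] no large cluster meets $\Lambda_{w+1}(z)$ for a coarse point $z\in\Lambda_{2L^2n}$,
\item[(G3)] no foot in $\Lambda_{2L^2n}$ is within distance $\eps n$ of a large cluster other than its own,
\item[(G4)] the conclusion of Proposition~\ref{prop:nocross} holds with $R=3L^2$.
\end{enumerate}
By Lemma~\ref{lem:basic}(1), (G1) is likely for large $L$, and (G2) is then likely for small $\delta$.

To treat (G3), consider the clusters that avoid the boxes in (G2). Each of their strands crosses one of boundedly many annuli of size comparable to $w$ inside its corridor. By Lemma~\ref{lem:basic}(2), the expected number of their feet is at most $C(L,\delta)$. A cluster determines its own feet. Given the cluster, (D) shows that another large cluster comes within $\eps n$ of a given foot with probability at most $C\eps^\alpha$. So (G3) is likely for small $\eps$, and (G4) is then likely for large $n$.

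We may therefore let $L\to\infty$ and $\delta,\eps\to0$ slowly with $n$, so that $\phi(\mathcal G)\to1$. We do so from now on.

\subsection{A planar picture}
A compact set \emph{encloses} the points in the bounded components of its complement. Disjoint compact connected sets that enclose a common point are linearly ordered by enclosure.

\begin{lemma}\label{lem:nest}
On $\mathcal G$, one can assign to the large clusters $\cC$ meeting $\Lambda_{Ln}$ pairwise disjoint, possibly empty, compact connected sets $\widehat\cC\subset\R^2\setminus n\Z^2$ with the following properties.
\begin{enumerate}
\item The sets depend only on $\omega$, and $\widehat\cC$ lies within distance $2n$ of $\cC$.
\item The winding number of the flow of $\cC$ around coarse points extends to a locally constant function $\tau_\cC$ on $\R^2\setminus\widehat\cC$ that vanishes on the unbounded component.
\item For a family $\cF$ of these clusters, let
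\begin{equation}\label{eq:nest}
h_\cF(z)=\prod_{\cC\in\cF:\ \widehat\cC\textnormal{ encloses }z}\tau_\cC(z),
\end{equation}
with the outermost factor first. If all strands of a coarse edge $e$ from $z$ to $z'$ belong to clusters in $\cF$, then $g_e=h_\cF(z)^{-1}h_\cF(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider two connected open subgraphs of a rectangle that belong to different large clusters. Their feet on the boundary of the rectangle cannot interlace. Otherwise, simple paths between these feet would have intersection number $\pm1$, contrary to (G3) and (G4).

Apply this first to a corridor. Of two strands from different clusters, one precedes the other on both long sides, whichever feet are compared. Fluxes of the same cluster commute. Hence $g_e$ does not depend on the ordering convention, is inverted when $e$ is reversed, and is transported by lattice symmetries. Mark one point on $e$ for each strand, in the order of the strands.

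Now enlarge a coarse face by $w$ on all four sides. Consider the open edges of large clusters that lie in the enlarged face but not in its boundary, and call their connected components \emph{pieces}. Each strand of the four sides lies in one piece. By (G2), flow can leave a piece only through the outer sides of the corridors. A component in a corridor that touches only one long side has zero net flow through it. So the outward fluxes of the strands of a piece sum to zero.

By the first paragraph, the marks of two pieces from different clusters do not interlace. Identify the face with a round disc, and join the marks of each piece by a star inside their convex hull. Let $\widehat\cC$ be the union of the stars of $\cC$ over all faces. These sets are disjoint. An open path crosses a corridor only along a strand, and between two consecutive such crossings it stays in one piece. Hence $\widehat\cC$ is connected.

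The fluxes define a divergence-free flow on $\widehat\cC$ with the same total flux through each coarse edge as the original flow. Its winding number is the required function $\tau_\cC$.

Finally, move $z$ along $e$ across a mark of $\cC$. Every other set that encloses $z$ also encloses $\widehat\cC$, so only the last factor in \eqref{eq:nest} changes. It changes by the flux of the strand, which proves (3).
\end{proof}

By Lemma~\ref{lem:nest} and Lemma~\ref{lem:basic}(2), the word length of each $g_e$ is tight as $n\to\infty$. We rescale the coarse lattice to $\Z^2$ and fix a subsequential limit $\mathbb P$ of the laws of $(g_e)$, with expectation $\mathbb E$. Under $\mathbb P$ there is a \emph{height function}
\[
h:\Z^2\to\Gamma,\qquad g_{(z,z')}=h(z)^{-1}h(z'),
\]
defined up to left multiplication by a constant. Its law is invariant under the isometries of $\Z^2$.

\begin{remark}
For planar $\mathsf G$, the function $\tau_\cC$ plays the role of the dual spin configuration attached to a cluster in~\cite{Lis}. Formula \eqref{eq:nest} is a non-commutative version of the expression given there for the height as a sum over clusters.
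\end{remark}

\section{Properties of the height function}\label{sec:prop}

Let $\T$ be the tree whose vertices are the cosets $g\Z_2$ and $g\Z_3$, and in which each $g\in\Gamma$ is an edge joining these two cosets. The vertices have degrees $2$ and $3$. Let $o$ be the vertex $\Z_2$, and set $\bar h(z)=h(z)o$. We write $[v,v']$ for the geodesic between two vertices.

For a vertex $v$, let $\Phi(v)\in\{0,1\}^\Gamma$ be the indicator of the edges $g$ such that $v$ lies on the same side of $g$ as $g\Z_3$. For a finitely supported $f:\Z^2\to\R$ with zero sum, define
\[
\Phi(f)=\sum_zf(z)\,\Phi(\bar h(z))\in\ell^2(\Gamma).
\]
We denote by $\lambda$ the left regular representation. Replacing $h$ by $gh$ replaces $\Phi(f)$ by $\lambda_g\Phi(f)$.

\subsection{Reflection positivity}
Let $\theta$ be the reflection in a mirror. Let $\mathbb H$ be the set of points of $\Z^2$ on one side of the mirror and at distance at least $5$ from it. An \emph{$\mathbb H$-observable} is a random vector $U(h)=\lambda_{h(z_0)}U_0$, where $z_0\in\mathbb H$ and $U_0$ is a square-integrable $\ell^2(\Gamma)$-valued function of the increments of $h$ in $\mathbb H$. An example is $\Phi(f)$ for $f$ supported in $\mathbb H$, by Proposition~\ref{prop:var} below.

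\begin{proposition}\label{prop:RP}
The symmetric bilinear form $(U,V)\mapsto\mathbb E\langle U(h),V(h\circ\theta)\rangle$ on $\mathbb H$-observables is positive semi-definite.
\end{proposition}

\begin{proof}
By density, we may assume that $\|U_0\|\leq1$ and that $U_0$ depends on finitely many increments. The difficulty is that the increments near the mirror depend on both sides. We get around it by crossing the mirror at places where they are trivial.

Work at finite $n$. Let $z$ be a coarse point on the mirror. Let $z^+\in n\mathbb H$ be the point reached from $z$ by ten coarse steps in a fixed lattice direction. Define $U_z=\lambda_gU_0$, where $g$ is the product of the increments along a fixed coarse path in $n\mathbb H$ from $z^+$ to $nz_0$.

Fix a small $\eta>0$ and let $s=\eta n/20$. Choose at most $C/\eta$ points $x$, spaced by at most $s/2$, along the part of the segment from $z$ to $z^+$ that is outside $\Lambda_{\eta n}(z)$. Let $\mathcal A_z$ be the decreasing event that none of the annuli $x+A(s,2s)$ is crossed. Both $U_z$ and $\mathcal A_z$ depend only on one side of the mirror. With $\mathcal B_z=\mathcal A_z\cap\Theta\mathcal A_z$, Lemma~\ref{lem:RP} gives
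\begin{equation}\label{eq:RPz}
\mathbf E\big[\mathbf 1_{\mathcal B_z}\langle U_z,\Theta U_z\rangle\big]\geq0 .
\end{equation}
By FKG, $p=\phi(\mathcal B_z)\geq c(\eta)>0$. Also by FKG, given $\mathcal B_z$, a large cluster meets $\Lambda_{2\eta n}(z)$ with probability at most $C\eta^\alpha$. If none does, then for large $n$ there is no strand between $z$ and $z^+$, nor on the mirror image of this segment. Outside an event of vanishing probability, the inner product in \eqref{eq:RPz} then equals $X=\langle U(h),U(h\circ\theta)\rangle$, which does not depend on $z$.

Sum \eqref{eq:RPz} over $k$ consecutive coarse points on the mirror, and set $Y=(kp)^{-1}\sum_z\mathbf 1_{\mathcal B_z}$. We obtain $\mathbf E[YX]\geq-C\eta^\alpha-o(1)$ as $n\to\infty$. By Lemma~\ref{lem:basic}(1), $\mathbf E|Y-1|\to0$ as $k\to\infty$, uniformly in large $n$. Letting $n\to\infty$, then $k\to\infty$, and then $\eta\to0$, we get $\mathbb E[X]\geq0$.
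\end{proof}

\subsection{Logarithmic fluctuations}
The next lemma is where the choice of the group matters.

\begin{lemma}\label{lem:walk}
Let $X_1,\dots,X_m$ be independent and alternately uniform on $\Z_2$ and on $\Z_3$, in either order. Then $X_1\cdots X_m$ takes any given value in $\Gamma$ with probability at most $\rho^{m-1}$, where $\rho=(1+\sqrt2)/\sqrt6<1$.
\end{lemma}

\begin{proof}
Let $P_2$ and $P_3$ be the orthogonal projections of $\ell^2(\Gamma)$ that average over the cosets of $\Z_2$ and of $\Z_3$. Then $\sqrt6\,\|P_2P_3\|$ is the norm of the adjacency operator of $\T$. Orient $\T$ towards an end. The edges pointing to vertices of degree two form a matching, and the remaining edges form disjoint stars with two leaves. The norm is thus at most $1+\sqrt2$, that is, $\|P_2P_3\|\leq\rho$. An alternating product of $m$ of these projections has norm at most $\|P_2P_3\|^{m-1}$.
\end{proof}

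Condition on $\omega$ and on the types. Then $\tau_\cC(z)$ is a homomorphic image of a uniform flow. Since $2$ and $3$ are prime, it is either identically zero or uniform in its group. It is uniform if $\cC$ contains a closed path winding once around $z$. Different clusters are independent. After deleting the identically trivial factors and merging neighbouring factors of the same type, any subproduct of \eqref{eq:nest} is therefore of the form in Lemma~\ref{lem:walk}.

In the next two proofs we work on $\mathcal G$ and measure distances in coarse units. The bounds are uniform in large $n$ and involve finitely many increments, so they pass to $\mathbb P$.

\begin{proposition}\label{prop:var}
If $f$ has zero sum and is supported in $\Lambda_N$, $N\geq1$, then
\[
\mathbb E\|\Phi(f)\|^2\leq C\sum_{x,y}|f(x)f(y)|\Big(1+\log_+\frac N{1+|x-y|}\Big).
\]
\end{proposition}

\begin{proof}
Take $h=h_\cF$, where $\cF$ consists of the large clusters meeting $\Lambda_{N+1}$. Let $(x|y)$ be the number of edges common to $[o,\bar h(x)]$ and $[o,\bar h(y)]$. Then
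\[
\|\Phi(f)\|^2=\sum_{x,y}f(x)f(y)\,(x|y).
\]
Let $k$ be the number of sets $\widehat\cC$, $\cC\in\cF$, that enclose both $x$ and $y$. They give the first $k$ factors of $h(x)$. Thus $h(x)=SX_1\cdots X_m$, where $S$ is a product of $k$ letters. Given $\omega$ and the types, the alternating sequence $(X_j)$ is independent of $S$ and $h(y)$.

The partial products of $h(x)$ form a connected set of edges of $\T$ that contains $[o,\bar h(x)]$. The edge $SX_1\cdots X_j$ is at most $j$ steps away from $S$, and $[o,\bar h(y)]$ has at most $2j+3$ such edges. By Lemma~\ref{lem:walk}, the conditional expectation of $(x|y)$ is at most
\[
k+1+\sum_{j\geq1}(2j+3)\rho^{j-1}\leq k+C .
\]
A cluster counted by $k$ has diameter at least $c(1+|x-y|)$, and it meets $\Lambda_{Cs}(x)$ if its diameter is $s$. By Lemma~\ref{lem:basic}(2), each dyadic range of diameters below $N$ contributes at most $C$ to the expectation of $k$. So do all the clusters in $\cF$ of diameter at least $N$ together.
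\end{proof}

\subsection{Transience}

\begin{proposition}\label{prop:trans}
For every $k\geq0$ there is a function $\eps_k(t)$, tending to $0$ as $t\to\infty$, with the following property. If $r\geq1$, $x,x'\in\Lambda_r$ and $z,z'\notin\Lambda_{tr}$, then
\[
\mathbb P\Big(\operatorname{dist}\big([\bar h(x),\bar h(x')],[\bar h(z),\bar h(z')]\big)\leq k\Big)\leq\eps_k(t).
\]
\end{proposition}

\begin{proof}
Let $\cF$ consist of the large clusters meeting a box that contains the four points well inside it. Let $\mathcal M$ consist of those for which $\widehat\cC$ lies in $\Lambda_{tr}\setminus\Lambda_r$ and encloses $\Lambda_r$. A set nested between two such sets has the same property. So, if $\mathcal M$ is not empty,
\[
h(x)=YXW,\qquad h(x')=YXW',
\]
where $X$ is the product over $\mathcal M$ and $Y$ is the product over the sets enclosing all of them. Given $\omega$ and the types, $X$ is an alternating product of some length $m$, independent of $Y,W,W',h(z),h(z')$. Corollary~\ref{cor:nested} and the independence of the types show that $m\to\infty$ in probability as $t\to\infty$, uniformly in $r$ and in large $n$.

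Multiply all heights on the left by $Y^{-1}$. The first geodesic in the statement is then covered by $X[o,Wo]$ and $X[o,W'o]$. The second is covered by two geodesics that start at $o$ and are independent of $X$. If geodesics starting at $Xo$ and at $o$ come within distance $k$ of each other, they do so at vertices of $[o,Xo]$. This segment has length at most $m+1$.

Hence $X$ maps one of $2(m+2)$ given vertices to within distance $k$ of one of $2(m+2)$ given vertices. Vertex stabilizers have order at most three, so there are at most $C(k)(m+2)^2$ such elements of $\Gamma$. By Lemma~\ref{lem:walk}, the conditional probability is at most $C(k)(m+2)^2\rho^{m-1}$.
\end{proof}

\section{Harmonicity and the proof of the main theorem}\label{sec:harm}

\subsection{Four mirrors}
We begin with a statement about spectral measures. Its second step is a form of the flat tube theorem of Malgrange and Zerner, for which we give a short proof.

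\begin{lemma}\label{lem:spec}
Let $\nu$ be a measure on $\R^2\setminus\{0\}$ that is invariant under the symmetries of the square and satisfies $\sup_{P>0}\nu(P\leq|p|\leq2P)<\infty$. Suppose that
\[
\int\widehat f\ \overline{\widehat{f\circ\theta}}\,d\nu\geq0
\]
whenever $\theta$ is the reflection in an axis or a diagonal, and $f\in C_c^\infty(\R^2)$ is real, has zero mean and is supported strictly on one side. Then $d\nu=H(p)|p|^{-2}dp$, where $H$ is bounded and continuous and has a limit at the origin.
\end{lemma}

\begin{proof}
In this proof $|p|$ is the Euclidean norm.

\emph{Step 1.} Let $(a,b)$ be the coordinates of $p$ normal and parallel to one of the four lines. Let $B$ be a compact interval in $(0,\infty)$, and let $G$ be the Fourier transform of the even measure $\nu_B=\nu(\cdot\times B)$. Take $f$ to be a product of a function of the normal variable and a function $\chi$ of the parallel variable, and let $|\widehat\chi|^2$ approximate the indicator of $B\cup(-B)$. This shows that the kernel $G(s+t)$ is positive semi-definite on test functions supported in $(0,\infty)$.

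We have $\nu_B[-P,P]=O(\log P)$ as $P\to\infty$. So $G$ smoothed at scale $1/P$ is bounded by $O(\log P)$. The Bernstein--Widder theorem~\cite{Wid} says that a bounded continuous function on a half-line with such a kernel is the Laplace transform of a positive measure on $[0,\infty)$. Applying it after smoothing, we get
\[
G(t)=\int e^{-E|t|}\varrho_B(dE)\quad\text{for }t\neq0,\qquad\varrho_B[0,P]=O(\log P).
\]
The difference of the two sides is supported at the origin. Its Fourier transform is a polynomial whose integrals over $[-P,P]$ against the absolute value grow at most logarithmically, so it vanishes. Therefore
\begin{equation}\label{eq:KL}
\nu_B(da)=\int\frac{E\,da}{\pi(E^2+a^2)}\,\varrho_B(dE),
\end{equation}
where $E=0$ stands for the unit mass at $a=0$. By uniqueness, $\varrho_B$ is additive in $B$, so it comes from a measure $\varrho(dE,db)$.

\emph{Step 2.} Restrict $\nu$ to the quadrant $a,b>0$, and pass to the variables $s=\log a$ and $t=\log b$. By \eqref{eq:KL}, $\nu$ is the convolution in $s$ of $(\pi\cosh s)^{-1}$ with a positive measure $\nu_1$. Using the perpendicular mirror, it is also the convolution in $t$ of the same function with a positive measure $\nu_2$. The mass of $\nu$ on unit squares is bounded, and hence so are the masses of $\nu_1$ and $\nu_2$.

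Let $\sigma,\tau$ be the variables dual to $s,t$, and let $c_1=\cosh(\pi\sigma/2)$ and $c_2=\cosh(\pi\tau/2)$. Then $\widehat\nu=\widehat\nu_1/c_1=\widehat\nu_2/c_2$. The multipliers $c_i/(c_1+c_2)$ have bounded derivatives and sum to one. Therefore
\[
\nu=\zeta*(\nu_1+\nu_2),\qquad\text{where }\ \widehat\zeta=\frac1{c_1+c_2}.
\]
The function $\widehat\zeta$ and all its derivatives are $O(e^{-\frac\pi2\max(|\sigma|,|\tau|)})$. So $\zeta$ is holomorphic for $|\operatorname{Im}s|+|\operatorname{Im}t|<\pi/2$ and decays rapidly in the real directions. It follows that $\nu$ has a density in this quadrant that extends holomorphically to
\begin{equation}\label{eq:tube}
|\arg a|+|\arg b|<\pi/2 .
\end{equation}
The open quadrants of the axis frame and of the diagonal frame cover $\R^2\setminus\{0\}$. So $\nu$ has a continuous density, which we write as $H(p)|p|^{-2}$.

\emph{Step 3.} Fix one frame $(a,b)$. The coordinates in the other frame are $(b\pm a)/\sqrt2$. If $b>0$ and $a$ is complex with $|a|<b$, then
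\[
|\arg(b+a)|+|\arg(b-a)|=\Big|\arg\frac{b+a}{b-a}\Big|<\frac\pi2 .
\]
Let $B=[P,P']$. By \eqref{eq:tube} in the other frame, the density of $\nu_B$ is holomorphic in the disc $|a|<P$. By \eqref{eq:KL} and Stieltjes inversion, $\varrho_B$ is carried by $\{E\geq P\}$. For such $E$, the ratio $(P^2+a^2)/(E^2+a^2)$ is non-decreasing in $|a|$. Letting $P'\downarrow P$, we find that $H$ is non-decreasing in the absolute value of each coordinate, in both frames.

\emph{Step 4.} Let $|p'|\geq3|p|$. By symmetry we may assume that $p'_1\geq|p'_2|$. Step 3 gives
\[
H(p')\geq H(p'_1,0)\geq H(p'_1/2,p'_1/2)\geq H(p).
\]
Hence $H$ has a limit at the origin. Averaging over $3|p|\leq|p'|\leq6|p|$ shows that $H$ is bounded.
\end{proof}

For a bounded, compactly supported function $f$ on $\R^2$ with zero mean, and for an integer $N\geq1$, let
\[
\Phi_N(f)=\int f(x)\,\Phi\big(\bar h([Nx])\big)\,dx,\qquad K_N(f,f')=\mathbb E\langle\Phi_N(f),\Phi_N(f')\rangle,
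\]
where $[\cdot]$ denotes the nearest lattice point. By Proposition~\ref{prop:var}, if $f$ is supported in $\Lambda_R$ and $NR\geq1$, then
\begin{equation}\label{eq:KN}
K_N(f,f)\leq CR^4\|f\|_\infty^2 .
\end{equation}

\begin{proposition}\label{prop:harm}
There is a sequence $N_j\to\infty$ such that
\[
K_{N_j}(\Delta\psi,\Delta\psi\circ\theta)\to0
\]
whenever $\theta$ is the reflection in a mirror and $\psi\in C_c^\infty(\R^2)$ is supported strictly on one side of it.
\end{proposition}

\begin{proof}
By \eqref{eq:KN}, $K_N$ has a subsequential limit $K$ on smooth test functions with zero mean. This form is positive semi-definite, and it is invariant under all translations and under the symmetries of the square. By Proposition~\ref{prop:RP}, it is reflection positive for the axes and the diagonals.

The spectral representation of fields with stationary increments~\cite[Ch.~III]{GV} gives
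\[
K(f,f)=\int_{p\neq0}|\widehat f|^2d\nu+Q\big(\nabla\widehat f(0)\big)
\]
for a positive measure $\nu$ and a non-negative quadratic form $Q$. Applying \eqref{eq:KN} to $R^{-2}f(\cdot/R)$ for all $R>0$ shows that $Q=0$ and that $\nu$ has bounded mass on dyadic annuli. So Lemma~\ref{lem:spec} applies.

Fix an integer $M$. Along the subsequence, $K_{NM}(\Delta\psi,\Delta\psi\circ\theta)$ converges to
\[
\int H(p/M)\,|p|^2\,\widehat\psi\ \overline{\widehat{\psi\circ\theta}}\,dp .
\]
As $M\to\infty$, this tends to a multiple of $\int\nabla\psi\cdot\nabla(\psi\circ\theta)$, which is zero because the supports are disjoint. A diagonal argument over a countable dense family of test functions, together with \eqref{eq:KN}, gives the sequence $N_j$.
\end{proof}

\subsection{The contradiction}
We now build a non-zero, non-negative harmonic function outside a square that vanishes at infinity. No such function exists in the plane.

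\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to show that \eqref{eq:B} is impossible.

Apply Proposition~\ref{prop:trans} with $x=x'=0$. As $z,z'\to\infty$, the distance from $\bar h(0)$ to $[\bar h(z),\bar h(z')]$ tends to infinity in probability. Hence $\bar h(z)$ converges in probability to a random end $\xi$ of $\T$. This end is determined, equivariantly, by the restriction of $h$ to any half-plane. For a vertex $v$, let $\T_v$ be the set of vertices whose ray to $\xi$ passes through $v$.

Let $\Lambda'=\Lambda_1((4,0))$. Given $h$, let $\mu$ and $\mu'$ be the laws of $\bar h([Nx])$ for $x$ uniform in $\Lambda_1$ and in $\Lambda'$ respectively. The vertices $v$ with $\mu(\T_v)\geq2/3$ form a ray $v_0,v_1,\dots$ leading to $\xi$. For an integer $k$ chosen below, define
\[
\varphi_N(y)=\mathbb P\big(\bar h([Ny])\in\T_{v_k}\big),\qquad y\in\R^2 .
\]
Let $\varphi$ be a weak-$*$ limit point in $L^\infty$ of $\varphi_{N_j}$, where $N_j$ is the sequence from Proposition~\ref{prop:harm}. Clearly $0\leq\varphi\leq1$.

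\emph{The function $\varphi$ is not zero on $\Lambda'$.} For $f=(\mathbf 1_{\Lambda_1}-\mathbf 1_{\Lambda'})/4$ we have
\[
\|\Phi_N(f)\|^2=\sum_v\big(\mu(\T_v)-\mu'(\T_v)\big)^2 .
\]
If $\mu'(\T_{v_k})<1/3$, then each of $v_0,\dots,v_k$ contributes at least $1/9$ to this sum. By \eqref{eq:KN}, we can fix $k$, independent of $N$, so that this has probability at most $1/2$. The average of $\varphi_N$ over $\Lambda'$ is then at least $1/6$, and so is the average of $\varphi$.

\emph{The function $\varphi$ vanishes at infinity.} Let $x,x'$ be independent and uniform in $\Lambda_1$. We have $\mu(\T_{v_0})\geq2/3$, while $\mu(\T_v)<2/3$ for every other $v\in\T_{v_0}$. So, given $h$, the geodesic $[\bar h([Nx]),\bar h([Nx'])]$ contains $v_0$ with probability at least $2/9$. If moreover $\bar h([Ny])\in\T_{v_k}$, then the ray from $\bar h([Ny])$ to $\xi$ comes within distance $k$ of this geodesic. Proposition~\ref{prop:trans} with $z'\to\infty$ gives
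\[
\tfrac29\,\varphi_N(y)\leq\eps_k(\|y\|_\infty/2)
\]
for all large $y$, uniformly in $N$.

\emph{The function $\varphi$ is harmonic outside $\Lambda_2$.} Let $\psi\in C_c^\infty(\R^2)$ be supported in $\{x_1>2\}$, and let $\theta$ be the reflection in $\{x_1=2\}$. Let $U\in\ell^2(\Gamma)$ be the unit vector at the edge joining $v_k$ to $v_{k+1}$. We choose its sign so that $\langle U,\Phi(f)\rangle=\sum_zf(z)\mathbf 1\{\bar h(z)\in\T_{v_k}\}$ for all $f$ with zero sum.

The vector $U$ is determined equivariantly by $\xi$ and by the heights in $\Lambda_N$. For large $N$, it is therefore an observable of the half-plane to the left of the mirror $\{x_1=2N\}$. By the Cauchy--Schwarz inequality for the form in Proposition~\ref{prop:RP},
\[
\Big|\int\varphi_N\,\Delta\psi\Big|=\big|\mathbb E\langle U,\Phi_N(\Delta\psi)\rangle\big|\leq K_N(\Delta\psi,\Delta\psi\circ\theta)^{1/2}.
\]
The right-hand side tends to zero along $N_j$. So $\varphi$ is harmonic in $\{x_1>2\}$ by Weyl's lemma. The same argument applies to the other three half-planes, and together they cover $\R^2\setminus\Lambda_2$.

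A bounded harmonic function in a neighbourhood of infinity in the plane extends harmonically to infinity. Our function attains its minimum $0$ there, so it vanishes on all of $\R^2\setminus\Lambda_2$. This contradicts the lower bound on $\Lambda'$.
\end{proof}

\begin{remark}
To deduce a jump of the magnetization from Theorem~\ref{thm:main}, one needs a non-planar version of the renormalization of crossing probabilities in~\cite{DCST,DCT}. Those arguments use the fact that an open path acts as a wired boundary for everything on one side of it, and this fails when other edges can pass over the path. We leave this step open.
\end{remark}

\end{document}
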